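\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Stable solutions and global minimizers of semilinear elliptic equations in dimension $n\geq8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

A bounded entire solution of
\begin{equation}
-\Delta u=f(u)\quad\text{in }\R^{n} \label{eq}
\end{equation}
is called stable if $\int f'(u)\phi^{2}\leq\int|\nabla\phi|^{2}$ for all $\phi\in C_{0}^{\infty}(\R^{n})$. The conjecture of De Giorgi and the work of Dancer \cite{Da} lead to a general question: for which $f$ and which $n$ is there a bounded stable solution that is not one dimensional? We answer it for every real analytic $f$ and every $n\geq8$.

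The Allen-Cahn nonlinearity $f(u)=u-u^{3}$ is the best understood case. Savin \cite{S} proved that global minimizers are one dimensional for $n\leq7$, and del Pino-Kowalczyk-Wei \cite{DKW} found monotone solutions in $\R^{9}$ which are not. In $\R^{8}$, Pacard-Wei \cite{PW} constructed stable solutions asymptotic to the Simons cone, and Liu-Wang-Wei \cite{LWW} used them as barriers to obtain global minimizers. These constructions start from a Lyapunov-Schmidt reduction at nondegenerate wells. Recent preprints show that the saddle solution is a minimizer (Lee-Sarnataro \cite{LS}) and that stable solutions in $\R^{3}$ are one dimensional (\cite{CFFFS,LLWWWW}). The latter statement has been announced for all $n\leq7$ in \cite{OA}.

A second source of examples is the Lane-Emden equation. By Farina \cite{F}, it has nontrivial stable solutions exactly from the Joseph-Lundgren exponent on, which requires $n\geq11$. For $n\leq10$, bounded stable solutions of (\ref{eq}) are constant if they are radial (Cabr\'{e}-Capella \cite{CC}, Villegas \cite{V}) or if $f\geq0$ (Dupaigne-Farina \cite{DF}, building on \cite{CFRS}). For sign changing $f$, Liu-Wang-Wei-Wu \cite{LWWW} proved a Liouville theorem in every dimension, assuming that there is no nonconstant one dimensional stable solution and that $f$ is nondegenerate at its zeros.

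We show that these two mechanisms are the only ones, and that the first always operates from dimension $8$ on. Let $W'=-f$, and consider the following conditions on $f\in C^{1}(\R)$.

\begin{itemize}
\item[(M)] The zeros of $f$ are isolated, and near each zero $f$ is monotone on either side.
\item[(H)] There are zeros $a<b$ of $f$ with $W(a)=W(b)<W(s)$ for all $s\in(a,b)$.
\end{itemize}

Condition (M) is satisfied by every analytic $f\not\equiv0$, and it allows zeros of infinite order. Condition (H) says precisely that (\ref{eq}) has a heteroclinic solution, that is, a bounded strictly monotone solution in $\R$. When (H) holds, a \emph{minimizer} in an open set is a function with values in $[a,b]$ which minimizes
\[
J(u)=\int\frac{1}{2}|\nabla u|^{2}+W(u)
\]
among its compactly supported perturbations with values in $[a,b]$. It is \emph{global} if the set is $\R^{n}$. Minimizers solve (\ref{eq}), and the nonconstant ones take values in $(a,b)$ and are stable.

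\begin{theorem}
\label{Main}Let $f\in C^{1}(\R)$ satisfy (M).
\begin{enumerate}
\item If (H) holds, then for every $n\geq8$ there is a global minimizer which is not one dimensional. In $\R^{8}$ it is $O(4)\times O(4)$ invariant and its blow-down is the Simons cone.
\item If (H) fails and $n\leq10$, then every bounded stable solution is constant.
\end{enumerate}
\end{theorem}

In higher dimensions the order of the zeros matters. A zero $z$ of $f$ will be called \emph{absorbing} if $(s-z)f(s)<0$ for all $s\neq z$ near $z$. Define $N(p)$ by
\[
\begin{array}{c|ccccc}
p & 1 & 2 & 3 & 4,5,6 & \geq7\\ \hline
N(p) & \infty & 16 & 13 & 12 & 11
\end{array}
\]

\begin{theorem}
\label{All}Let $f$ be smooth with zeros of finite order, and let $n\geq8$. Then (\ref{eq}) has a bounded stable solution which is not one dimensional if and only if (H) holds or $f$ has a nonabsorbing zero of some order $p$ with $n\geq N(p)$. In all other cases every bounded stable solution is constant.
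\end{theorem}

For instance, the first dimension $n\geq8$ with such a solution is $8$ for $u(1-u^{2})^{3}$, it is $13$ for $u^{3}(1-u)$, it is $16$ for $u^{2}(1-u)$, and there is none for $u(1-u)$. The method of Jerison-Monneau \cite{JM} also gives counter-examples to the De Giorgi conjecture for all the potentials in Theorem \ref{Main} (1).

\begin{corollary}
\label{DG}If (M) and (H) hold, then for every $n\geq9$ equation (\ref{eq}) has a bounded solution with $\partial_{n}u>0$ which is not one dimensional.
\end{corollary}

We do not decide whether, for $3\leq n\leq7$ and a general $f$ satisfying (H), all bounded stable solutions are one dimensional.

Let us indicate the ideas. As in \cite{LWW}, the global minimizer is a limit of minimizers on large domains, and the difficulty is to keep the zero set near the origin. For degenerate wells no barriers are available. We vary the boundary data until there are two minimizers with the same data and opposite signs at the origin. If their zero sets were far from the origin, the distance between them would decay like $r^{-2}$. A Hardy inequality, which needs only qualitative information on the transition layers, shows that it decays faster. For the Liouville theorems, the set where $u$ stays away from the zeros of $f$ has codimension two, and its contribution can be absorbed in a Caccioppoli inequality. This leaves only the behavior of $f$ at a single zero.

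\section{Minimizers on large balls and their asymptotic behavior}

In this section we assume (M) and (H), normalized so that $a=-1$, $b=1$ and $W(\pm1)=0$. By (M) there is $c_{0}\in(0,1)$ with $W''(s)\geq0$ for $c_{0}\leq|s|\leq1$. Let $H'=\sqrt{2W(H)}$, $H(0)=0$, and put $\sigma=\int_{\R}H'^{2}$. For $X=(x,y)\in\R^{4}\times\R^{4}$ we use the coordinates
\[
r=|X|,\qquad\sin2\theta=\frac{|x|^{2}-|y|^{2}}{r^{2}},\quad|\theta|\leq\frac{\pi}{4}.
\]
On invariant functions, that is, functions of $(r,\theta)$, the volume element is a multiple of $r^{7}\omega(\theta)\,dr\,d\theta$ with $\omega=\cos^{3}2\theta$. The Simons cone is $\mathcal{C}=\{\theta=0\}$. We shall use three known facts.

(A) If two minimizers in a ball satisfy $u\leq v$ on the boundary, then $\min(u,v)$ and $\max(u,v)$ are minimizers. By the strong maximum principle, $u\equiv v$, or $u<v$, or else the boundary values agree and $v<u$.

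(B) Let $u_{i}$ be minimizers in $\rho_{i}\Omega$, $\rho_{i}\to\infty$. Along a subsequence, $u_{i}(\rho_{i}\cdot)$ converges in $L_{loc}^{1}(\Omega)$ to $1$ on a perimeter minimizing set $E$ and to $-1$ outside it. The rescaled measures $\frac12|\nabla u_{i}|^{2}$, $W(u_{i})$ and $\nabla u_{i}\otimes\nabla u_{i}$ converge to $\frac{\sigma}{2}$, $\frac{\sigma}{2}$ and $\sigma\nu\otimes\nu$ times the area measure of $\partial E$ (\cite{Mo,LM}). No nondegeneracy of $W$ is needed here.

(C) The space $\R^{8}$ is foliated by invariant area minimizing hypersurfaces $\Gamma_{\mu}$, $\mu\in\R$, with $\Gamma_{0}=\mathcal{C}$ (\cite{BDG,HS}). For $\mu\neq0$, $\Gamma_{\mu}$ is smooth, has distance $|\mu|$ from the origin, and is a graph $\theta=\theta_{\mu}(r)$, $r\geq|\mu|$, where $\mu\theta_{\mu}>0$ and
\begin{equation}
\theta_{\mu}(r)=(c_{\ast}+o(1))\mu^{3}r^{-3}\quad\text{as }r\to\infty,\qquad c_{\ast}>0. \label{leaf}
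\end{equation}
The foliation is a calibration, so each leaf is the only minimizer with its boundary values in any ball centered at $0$. Every nonempty invariant minimizing boundary in $\R^{8}$ is a leaf, by \cite{SS}, because its tangent cone at infinity must be $\mathcal{C}$.

\begin{lemma}
\label{unif}In (B), the convergence is locally uniform in $\Omega\setminus\partial E$.
\end{lemma}

\begin{proof}
Let $D(\rho)=\rho^{-7}J(u,B_{\rho})$. By (B) and the density estimate for perimeter minimizers, there are $\varepsilon_{0},\rho_{0}$ with the following property: if $u$ is a minimizer in $B_{\rho}$, $\rho\geq\rho_{0}$, and $D(\rho)\leq\varepsilon_{0}$, then $D\leq\varepsilon_{0}$ on $[\rho/4,\rho/2]$. Suppose $X_{i}/\rho_{i}$ converges to a point of $\Omega\setminus\partial E$. Iterating this property, we see that any limit $U$ of $u_{i}(X_{i}+\cdot)$ is a global minimizer with $D(\rho)\leq\varepsilon_{0}$ for $\rho\geq\rho_{0}$. By (B) again, $D(\rho)\to0$ as $\rho\to\infty$. Since $D$ is nondecreasing for entire solutions (\cite{Mo2,CGS}), $U\equiv\pm1$. The sign is determined by the $L^{1}$ convergence and continuity.
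\end{proof}

\subsection{A pair of minimizers with the same boundary values}

For $|\alpha|\leq\frac12$, consider the minimizers in $B_{R}\subset\R^{8}$ with boundary values
\begin{equation}
H\left(\tfrac{R}{2}(\sin2\theta-\alpha)\right). \label{data}
\end{equation}
They are invariant by (A), since a minimizer and its image under $O(4)\times O(4)$ agree at the origin. They also satisfy $u_{\theta}\geq0$. Indeed,
\[
y_{1}\partial_{x_{1}}u-x_{1}\partial_{y_{1}}u=\frac{x_{1}y_{1}}{|x||y|}u_{\theta}
\]
solves the linearized equation and is nonnegative on the boundary of $B_{R}\cap\{x_{1},y_{1}>0\}$. The maximum principle holds there, because $u$ is stable in $B_{R}$.

Suppose $R_{i}\to\infty$ and $\alpha_{i}\to\alpha$. Then (B) holds on the closed unit ball, with no energy on the sphere, and $\partial E$ is the leaf through $\{r=1,\ \sin2\theta=\alpha\}$. This is the usual Dirichlet version of (B). For the upper bound one takes $H(R_{i}d_{i}(X/R_{i}))$, where $d_{i}$ is the signed distance to the leaf with parameter $\alpha_i$, modified in a thin collar so as to match (\ref{data}).

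By Lemma \ref{unif}, for large $R$ all minimizers have $u(0)<0$ when $\alpha=\frac12$, and $u(0)>0$ when $\alpha=-\frac12$. The set of $\alpha$ for which some minimizer has $u(0)\leq0$ is closed, and so is the analogous set with $u(0)\geq0$. These sets cover $[-\frac12,\frac12]$, so they meet. We obtain $\alpha_{R}$ and two minimizers $u_{R}$, $v_{R}$, possibly equal, with the same boundary values and
\[
u_{R}(0)\leq0\leq v_{R}(0).
\]
Lemma \ref{unif} also shows that $\alpha_{R}\to0$. Let $\lambda_{R}$ be the larger of the distances from the origin to $\{u_{R}=0\}$ and to $\{v_{R}=0\}$. Since the limit at scale $R$ is $\mathcal{C}$, we have $\lambda_{R}/R\to0$.

\begin{proposition}
\label{bounded}$\lambda_{R}$ remains bounded as $R\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main} (1)]
By Proposition \ref{bounded}, a subsequence of $u_{R}$ converges to an invariant global minimizer which vanishes somewhere. It is not constant, since $W(0)>0$. An invariant function of one linear variable is constant, so it is not one dimensional. By Lemma \ref{unif} and (C) its blow-down is $\mathcal{C}$. For $n>8$ we add dummy variables.
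\end{proof}

\subsection{Asymptotic analysis of the transition layers}

To prove Proposition \ref{bounded}, assume that $\lambda=\lambda_{R}\to\infty$ along a sequence, and write $u,v$ for $u_{R},v_{R}$. From now on, $o(1)$ denotes a quantity which tends to $0$ along every sequence of pairs $(R,r)$ with $r\leq R$ and $r/\lambda_{R}\to\infty$. Equivalently, it is uniformly small for $\Lambda\lambda\leq r\leq R$ when $\Lambda$ is large. By Lemma \ref{unif} and (C), along any such sequence the limit of $u$ and of $v$ at scale $r$ is the cone $\mathcal{C}$.

\begin{lemma}
\label{profile}Let $w$ be $u$ or $v$. If $\Lambda$ is large and $\Lambda\lambda\leq r\leq R$, then $w(r,\cdot)$ has exactly one zero $h_{w}(r)$. Moreover $h_{w}=o(1)$ and $rh_{w}'=o(1)$. With $z=r(\theta-h_{w})$ and $\partial_{z}=r^{-1}\partial_{\theta}$,
\begin{equation}
|w-H(z)|+|w_{z}-H'(z)|+|w_{r}|=o(1)\quad\text{for bounded }z, \label{local}
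\end{equation}
\begin{equation}
(1+|z|)|\nabla w|+(1+z^{2})\left(W(w)+|W'(w)|\right)\leq C\quad\text{for all }z. \label{tail}
\end{equation}
\end{lemma}

\begin{proof}
Fix an even cut-off function $\chi(\theta)$, equal to $1$ for $|\theta|\leq\frac14$ and to $0$ for $|\theta|\geq\frac12$. The tensor $T=(\frac12|\nabla w|^{2}+W(w))I-\nabla w\otimes\nabla w$ is divergence free, so
\[
\int_{\partial B_{r}}T\xi\cdot\frac{X}{r}=\int_{B_{r}}T:D\xi
\]
for Lipschitz fields $\xi$. If $\xi$ is homogeneous of degree one, then by (B) the right hand side is $r^{7}(\sigma\int_{\mathcal{C}\cap B_{1}}\operatorname{div}_{\mathcal{C}}\xi+o(1))$. The field $\xi=\chi\partial_{\theta}$ is normal to the minimal cone $\mathcal{C}$, and therefore
\begin{equation}
\int\chi\omega\,w_{r}w_{\theta}\,d\theta=o(1). \label{momentum}
\end{equation}
Taking $\xi=X$ and $r=R$, we get
\[
R^{-6}\int_{\partial B_{R}}\left(\tfrac12w_{z}^{2}+W(w)-\tfrac12w_{r}^{2}\right)\to\sigma\mathcal{H}^{6}(\mathcal{C}\cap\partial B_{1}).
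\]
By (\ref{data}) the first two terms alone have this limit. Hence
\begin{equation}
R^{-6}\int_{\partial B_{R}}w_{r}^{2}\to0. \label{neumann}
\end{equation}

Take a sequence of zeros of $w$ with $r/\lambda\to\infty$ and $|\theta|\leq\frac18$. Translating them to the origin, we obtain a $C^{1}_{loc}$ limit $U$ which depends on two variables, radial and angular, and has $U(0)=0$. If $R-r$ is bounded, $U$ is defined in a half plane. Its normal derivative vanishes by (\ref{neumann}), and its boundary values are $\pm1$ or a translate of $H$. By unique continuation, $U=H(z)$. If $R-r\to\infty$, then $U$ is a nonconstant minimizer in $\R^{2}$. Bounded stable solutions in the plane are one dimensional for any $f$ (\cite{BCN,GG}), so $U=H(e\cdot\,)$ for a unit vector $e=(e_{r},e_{\theta})$, $e_{\theta}\geq0$. Suppose $e_{\theta}>0$. Since $w_{\theta}\geq0$ and $\nabla w$ is bounded, the angles outside a large multiple of $1/r$ from the zero contribute little to (\ref{momentum}). Thus (\ref{momentum}) gives $\sigma e_{r}=0$. In all cases, either $e_{r}=0$ or $|e_{r}|=1$.

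Now fix a sequence of pairs $(R,r)$. By Lemma \ref{unif}, each sphere of radius between $r/2$ and $3r/4$ contains a zero with $\theta=o(1)$. By (B), $\int_{B_{r}}w_{r}^{2}=o(r^{7})$, so $e_{r}=0$ along some sequence of these zeros. Follow the nodal curve from there. By continuity and the above alternative, $w_{r}=o(1)$ persists along it as long as $|\theta|\leq\frac18$. So the curve is a graph of slope $o(1)$, and it reaches the radius $r$ at an angle $o(1)$. Together with $w_{\theta}\geq0$ this proves everything except (\ref{tail}).

Let $d=z(X_{0})$ be large and positive; the negative side is similar. The function $z$ has bounded gradient. So for a small fixed $\gamma$ we have $z\geq d/2$ and $w\geq c_{0}$ in $D=B_{\gamma d}(X_{0})\cap B_{R}$. On $[c_{0},1]$, $f$ is nonnegative and nonincreasing. It follows that $H'$ is convex, decreasing and integrable near $+\infty$, whence $H'\leq C/z$ and $f(H)=|H''|\leq C/z^{2}$. In particular $f(w)\leq C/d^{2}$ on $\bar{D}\cap\partial B_{R}$, and the derivatives of (\ref{data}) of order $j=1,2$ are $O(d^{-j})$ there.

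Let $X_{1}$ minimize $w+2|X-X_{0}|^{2}/(\gamma d)^{2}$ over $\bar{D}$. It does not lie on $\partial B_{\gamma d}(X_{0})$. If it is an interior point, then $f(w(X_{1}))=-\Delta w(X_{1})\leq C/d^{2}$, and the same bound holds if $X_{1}\in\partial B_{R}$. Since $w(X_{0})\geq w(X_{1})$, we get $f(w(X_{0}))\leq C/d^{2}$. Finally $W(w)\leq(1-w)f(w)$, and the gradient bound follows from elliptic estimates at scale $d$.
\end{proof}

\subsection{Comparison of the two minimizers}

We begin with a one dimensional inequality which is valid without a spectral gap.

\begin{lemma}
\label{oneD}Suppose $H(-L_{0})<-c_{0}$ and $H(L_{0})>c_{0}$. There are $L\geq L_{0}$ and $c>0$ such that
\[
\int_{-L}^{L}\varphi'^{2}+W''(H)\varphi^{2}\geq c\int_{-L}^{L}\varphi'^{2}
\]
for every $\varphi\in H^{1}(-L,L)$ vanishing at some point of $[-L_{0},L_{0}]$.
\end{lemma}

\begin{proof}
Otherwise take counter-examples with $L=j$, $c=1/j$, normalized by $\int_{-L_{0}}^{L_{0}}\varphi^{2}=1$. Since $W''(H)\geq0$ outside $[-L_{0},L_{0}]$, a subsequence converges to some $\varphi\not\equiv0$ which has a zero and satisfies $\varphi'\in L^{2}(\R)$ and $\int\varphi'^{2}+W''(H)\varphi^{2}\leq0$. By Hardy's inequality we may cut $\varphi$ off at infinity in this integral. For compactly supported functions the integral equals $\int H'^{2}|(\varphi/H')'|^{2}$. So $\varphi/H'$ is constant, a contradiction.
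\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Put $\tau=\log r$ and $z=r(\theta-h_{u})$. A prime on a function of $\tau$ alone means $d/d\tau$, while $\partial_{r}$ is taken at fixed $\theta$. We work in the range $\Lambda\lambda\leq r\leq R$.

\emph{Step 1. Decomposition.} We split $v-u$ into a shift and an orthogonal remainder, as in a Lyapunov-Schmidt reduction. Let $36\delta^{2}=\sigma/200$. Choose a smooth nondecreasing $\Psi$ with $\Psi'$ compactly supported in $(-1,1)$ and $\Vert\Psi'(H)-H'\Vert_{L^{2}(\R)}<\delta$. Define
\[
k(\tau)=\frac{\int\left(\Psi(u)-\Psi(v)\right)d\theta}{\Psi(1)-\Psi(-1)},\qquad V(r,\theta)=v(r,\theta+k\chi(\theta)),\qquad\phi=V-u.
\]
Both $k$ and $\phi$ vanish at $r=R$. By Lemma \ref{profile},
\begin{equation}
k=h_{v}-h_{u}+o(1)/r,\qquad k'=o(1). \label{k}
\end{equation}
Hence $V$ satisfies (\ref{local}) and (\ref{tail}) with the present $z$, and so does $u+t\phi$ for $t\in[0,1]$. The choice of $k$ gives $\int(\Psi(V)-\Psi(u))\,d\theta=0$, that is,
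\begin{equation}
\int\beta\phi\,d\theta=0\quad\text{for every }r,\qquad\beta=\int_{0}^{1}\Psi'(u+t\phi)\,dt\geq0. \label{orth}
\end{equation}
The function $\beta$ is supported in a fixed interval $|z|\leq L_{0}$, where $\beta=\Psi'(H)+o(1)$ and $\beta_{r}=o(1)$. We take $L_{0}$ so large that Lemma \ref{oneD} applies.

For a pair $(k,U)$, the energy of the function $w$ defined by $w(r,\theta+k\chi)=U(r,\theta)$ is a constant multiple of
\[
\mathcal{E}(k,U)=\int e^{7\tau}\int\left(\tfrac12AU_{r}^{2}-BU_{r}U_{z}+\tfrac12DU_{z}^{2}+AW(U)\right)dz\,d\tau,
\]
where, with $j=1+k\chi_{\theta}$ and $\bar{\omega}=\omega(\theta+k\chi)$,
\[
A=\bar{\omega}j,\qquad B=\bar{\omega}k'\chi,\qquad D=\bar{\omega}(1+k'^{2}\chi^{2})/j.
\]
Both $(0,u)$ and $(k,V)$ are critical points of $\mathcal{E}$.

\emph{Step 2. Coercivity.} Consider the second variation of $\mathcal{E}$ at $(tk,U)$, $U=u+t\phi$, in a direction $(\kappa,\varphi)$, where $\varphi$ satisfies the constraint (\ref{orth}). Write it as $\int e^{7\tau}(Q_{1}+Q_{2}+Q_{3})\,d\tau$, where $Q_{1}$ is quadratic in $\varphi$, $Q_{2}$ is quadratic in $\kappa$, and $Q_{3}$ is the mixed term. Let $\Vert\cdot\Vert$ be the norm of $L^{2}(\omega\,dz)$ at fixed $r$. We claim that for large $\Lambda$,
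\begin{equation}
Q_{1}+Q_{2}+Q_{3}\geq\sigma\left(0.99\,\kappa'^{2}-12.05\,\kappa^{2}\right). \label{coercive}
\end{equation}

First,
\[
Q_{1}=\int\left(A\varphi_{r}^{2}-2B\varphi_{r}\varphi_{z}+D\varphi_{z}^{2}+AW''(U)\varphi^{2}\right)dz.
\]
Here $A/\omega$ and $D/\omega$ are $1+o(1)$, $B/\omega=o(1)$, and $W''(U)\geq0$ for $|z|\geq L$. By (\ref{orth}), $\varphi$ has a zero in $[-L_{0},L_{0}]$. So Lemma \ref{oneD} and Hardy's inequality give
\begin{equation}
Q_{1}\geq\tfrac12\Vert\varphi_{r}\Vert^{2}+\tfrac{c}{2}\Vert\varphi_{z}\Vert^{2},\qquad\int_{|\theta|\leq1/2}\frac{\varphi^{2}}{1+z^{2}}\,dz\leq C\Vert\varphi_{z}\Vert^{2}. \label{Q1}
\end{equation}

The variations of $A,B,D$ in the direction $\kappa$, denoted by dots, are supported in $|\theta|\leq\frac12$ and have bounded coefficients. Since $\omega=1-6\theta^{2}+O(\theta^{4})$, at $\theta=k=k'=0$ we have
\[
\dot{A}=\dot{D}=0,\qquad\dot{B}=\kappa',\qquad\ddot{A}=-12\kappa^{2},\qquad\ddot{D}=2\kappa'^{2}-12\kappa^{2}.
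\]
For bounded $z$ we have $\theta=o(1)$. By (\ref{local}), (\ref{tail}), dominated convergence and the identity $W(H)=\frac12H'^{2}$,
\[
Q_{2}=\sigma(\kappa'^{2}-12\kappa^{2})+o(1)(\kappa^{2}+\kappa'^{2}).
\]
In the same way, using the second inequality in (\ref{Q1}) for the term containing $W'$,
\begin{align*}
Q_{3} & =2\int\left(\dot{A}(U_{r}\varphi_{r}+W'(U)\varphi)-\dot{B}(U_{z}\varphi_{r}+U_{r}\varphi_{z})+\dot{D}U_{z}\varphi_{z}\right)dz\\
& =-2\kappa'\int_{|\theta|\leq1/2}H'\varphi_{r}\,dz+o(1)(|\kappa|+|\kappa'|)(\Vert\varphi_{r}\Vert+\Vert\varphi_{z}\Vert).
\end{align*}
Differentiating the constraint gives $\int\beta\varphi_{r}\,dz=-\int\beta_{r}\varphi\,dz=o(1)\Vert\varphi_{z}\Vert$. So $H'$ may be replaced by $H'-\beta$ in the last integral. As $\omega>\frac19$ for $|\theta|\leq\frac12$, the resulting term is bounded in absolute value by
\[
6\delta|\kappa'|\Vert\varphi_{r}\Vert\leq\tfrac14\Vert\varphi_{r}\Vert^{2}+\tfrac{\sigma}{200}\kappa'^{2}.
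\]
This proves (\ref{coercive}). We now fix $\Lambda$.

\emph{Step 3. Fast decay.} Let $\mathcal{B}$ be the average over $t\in[0,1]$ of the second variations above, and let $Y=(k,\phi)$. Put $\tau_{0}=\log(\Lambda\lambda)$, and let $\zeta(\tau)$ increase linearly from $0$ to $1$ on $[\tau_{0},\tau_{0}+1]$ and equal $1$ afterwards. Subtracting the two Euler-Lagrange equations gives $\mathcal{B}(Y,\zeta^{2}Y)=0$. The difference $\mathcal{B}(\zeta Y,\zeta Y)-\mathcal{B}(Y,\zeta^{2}Y)$ involves only the part of $\mathcal{B}$ which is quadratic in the $\tau$-derivatives. Therefore
\[
\mathcal{B}(\zeta Y,\zeta Y)\leq C\int e^{7\tau}\zeta'^{2}\left(k^{2}+r^{-2}\Vert\phi\Vert^{2}\right)d\tau\leq Ce^{7\tau_{0}}.
\]
On the other hand, $\kappa=\zeta k$ vanishes at both ends, so $\int e^{7\tau}\kappa'^{2}\geq\frac{49}{4}\int e^{7\tau}\kappa^{2}$. Since $0.99\cdot\frac{49}{4}>12.05$, (\ref{coercive}) yields
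\begin{equation}
\int_{\tau_{0}+1}^{\log R}e^{7\tau}k^{2}\,d\tau\leq C\Lambda^{7}\lambda^{7}. \label{fast}
\end{equation}

\emph{Step 4. Slow decay.} By Lemma \ref{unif} and (C), at scale $\lambda$ the zero sets of $u$ and $v$ converge along a subsequence to leaves $\Gamma_{\mu_{1}}$ and $\Gamma_{-\mu_{2}}$, with $\max(|\mu_{1}|,|\mu_{2}|)=1$. Since $u(0)\leq0\leq v(0)$ and both functions increase with $\theta$, we have $\mu_{1},\mu_{2}\geq0$. Divide (\ref{fast}) by $\lambda^{7}$, and use (\ref{k}), $R/\lambda\to\infty$ and Fatou's lemma:
\[
\int_{3\Lambda}^{\infty}r^{6}\left(\theta_{\mu_{1}}(r)-\theta_{-\mu_{2}}(r)\right)^{2}dr<\infty.
\]
By (\ref{leaf}) the integrand tends to $c_{\ast}^{2}(\mu_{1}^{3}+\mu_{2}^{3})^{2}>0$, a contradiction.
\end{proof}

\subsection{Monotone solutions}

\begin{proof}[Proof of Corollary \ref{DG}]
We adapt the continuity argument of \cite{JM}. It suffices to take $n=9$. Let $v$ be the global minimizer in $\R^{8}$ found above, and denote points of $\R^{9}$ by $(X,t)$. For $\varepsilon\in(0,1]$, minimization on finite cylinders gives a minimizer $u_{\varepsilon}$ in $B_{R}\times\R$ with boundary values
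\[
H\left(\varepsilon t+(1-\varepsilon)H^{-1}(v(X))\right).
\]
A minimizer in this cylinder with boundary value $1$ has finite energy, by comparison with $1$. It is therefore close to $1$ on slices near both ends, and a second comparison shows that it equals $1$. The same holds for $-1$. Consequently, every minimizer with the above boundary values tends to $\pm1$ as $t\to\pm\infty$, and (A) applies to such minimizers. Comparing with translates in $t$, we find that $u_{\varepsilon}$ is unique. Hence it is invariant in $X$ and continuous in $\varepsilon$, and $\partial_{t}u_{\varepsilon}>0$.

Let $t_{\varepsilon}$ be given by $u_{\varepsilon}(0,t_{\varepsilon})=v(0)$, and put $m(\varepsilon)=\partial_{t}u_{\varepsilon}(0,t_{\varepsilon})$. Since $H(t)$ is a minimizer, $u_{1}=H(t)$ and $m(1)=\sqrt{2W(v(0))}$. As $\varepsilon\to0$, any limit $U$ of $u_{\varepsilon}(X,t+t_{\varepsilon})$ has boundary values $H(c+H^{-1}(v))$ for some $c\in[-\infty,\infty]$. Its limits $U^{\pm}$ as $t\to\pm\infty$ are minimizers in $B_{R}$ with $U^{-}(0)\leq v(0)\leq U^{+}(0)$. So $c=0$ by (A). Extended by $v$, the functions $U^{\pm}$ are minimizers in $B_{R+1}$ touching $v$, so $U^{\pm}=v$. Thus $m(\varepsilon)\to0$.

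Choose $\varepsilon=\varepsilon(R)$ with $m(\varepsilon)=m(1)/2$ and let $R\to\infty$. We obtain a global minimizer $u$ with $\partial_{t}u>0$, $u(0)=v(0)$ and $\nabla u(0)=\frac12m(1)e_{9}$. If it were one dimensional it would be a translate of $H(t)$, and then $\partial_{t}u(0)=m(1)$.
\end{proof}

\section{Stable solutions in the absence of heteroclinic solutions}

In this section $f$ satisfies (M) but not (H), and $u$ is a bounded stable solution in $\R^{n}$. Let $\mathcal{A}^{2}=|D^{2}u|^{2}-|\nabla|\nabla u||^{2}$ where $\nabla u\neq0$, and $\mathcal{A}=0$ elsewhere. The inequality of Sternberg-Zumbrun \cite{SZ} reads
\begin{equation}
\int\mathcal{A}^{2}\eta^{2}\leq\int|\nabla u|^{2}|\nabla\eta|^{2}. \label{SZ}
\end{equation}
The following reduction to a single zero is in the spirit of \cite{LWWW}.

\begin{lemma}
\label{zero}There is a zero $z$ of $f$, with $f'(z)\leq0$, such that for every $\delta>0$
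\[
\inf\Big\{\int_{B_{1}(x)}\mathcal{A}^{2}:|u(x)-z|\geq\delta\Big\}>0.
\]
\end{lemma}

\begin{proof}
Suppose $\int_{B_{1}(x_{i})}\mathcal{A}^{2}\to0$, and let $U$ be a limit of $u(x_{i}+\cdot)$. It is a bounded stable solution. Either $\nabla U=0$ in $B_{1}$, or $\nabla U$ has constant direction on an open set. By unique continuation $U$ is one dimensional. A nonconstant bounded stable solution in $\R$ is strictly monotone, so $U$ is a constant $z$, with $f(z)=0$ and $f'(z)\leq0$. Such sequences exist, since $\int_{B_{R}}\mathcal{A}^{2}\leq CR^{n-2}$ by (\ref{SZ}).

It remains to show that two different constants $z<z'$ cannot occur. Choose an interval $[s_{0},s_{1}]\subset(z,z')$ without zeros of $f$. By the above and (\ref{SZ}), the set $\{s_{0}\leq u\leq s_{1}\}$ has measure at most $CR^{n-2}$ in any ball of radius $R\geq1$. Let $g$ be the continuous function equal to $0$ below $s_{0}$, to $1$ above $s_{1}$, and affine in between. The average of $g(u)$ over $B_{R}(x)$ is continuous in $x$ and takes the values $0$ and $1$, so it equals $\frac12$ for some $x$. On that ball $|g(u)-\frac12|=\frac12$ outside a set of measure $CR^{n-2}$. The Poincar\'{e} inequality gives $cR^{n}\leq CR^{n-1}$, which is false for large $R$.
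\end{proof}

We normalize $z=0$. Let $S=S_{\delta}=\{|u|\geq\delta\}$ and $\eta=\eta_{R}=(1+|x|^{2}/R^{2})^{-n}$, so that $|\nabla\eta|\leq C\eta/R$. Put
\[
G=\int|\nabla u|^{2}\eta^{2},\qquad K=\int u^{2}\eta^{2}.
\]
By Lemma \ref{zero} and (\ref{SZ}), for $R\geq1$,
\begin{equation}
\int_{S}\eta^{2}+\int\mathcal{A}^{2}\eta^{2}\leq C_{\delta}R^{-2}G. \label{small}
\end{equation}
Since $G\leq CR^{n}$ and $\delta$ is arbitrary, it follows that $K=o(R^{n})$ as $R\to\infty$. If $w=u-c$ or $w=u-|u|$ or $w=u+|u|$, up to a factor $\frac12$ in the last two cases, the equation gives
\begin{equation}
\int|\nabla(w\eta)|^{2}=\int wf(u)\eta^{2}+\int w^{2}|\nabla\eta|^{2}. \label{test}
\end{equation}
That is, (\ref{test}) holds for $w=u-c$, $w=\min(u,0)$ and $w=\max(u,0)$.

\subsection{Dimensions $n\leq10$}

\begin{lemma}
\label{energy}In any dimension, $G=o(R^{n-2})$ as $R\to\infty$.
\end{lemma}

\begin{proof}
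Suppose first that $0$ is absorbing or that $f$ does not change sign at $0$. For small $\delta$ we can choose $c\in\{-\delta,0,\delta\}$ such that $(u-c)f(u)\leq0$ outside $S$. Then (\ref{test}) and (\ref{small}) give $G\leq C\delta^{2}R^{n-2}+C_{\delta}R^{-2}G$, with $C$ independent of $\delta$. The lemma follows in this case.

Otherwise, by (M), $f$ is nondecreasing on some interval $[-\delta,\delta]$. Extend this part of $f$ by constants to a function $\tilde{f}$, and let $F(s)=\int_{0}^{s}\tilde{f}$, so that $0\leq F(u)\leq u\tilde{f}(u)$. We use as a test function a version of Modica's $P$-function, $h=(|\nabla u|^{2}+2F(u))^{1/2}$. We have
\[
h\nabla h=(D^{2}u\nabla u-\Delta u\nabla u)+(\tilde{f}-f)(u)\nabla u.
\]
Writing the first term in a frame containing $\nabla u/|\nabla u|$, we see that it is bounded by $C\mathcal{A}|\nabla u|$. So $|\nabla h|\leq C(\mathcal{A}+1_{S})$. Also $f'(u)\geq0$ outside $S$. Let $\Phi=\int f(u)^{2}\eta^{2}$. Stability with the test function $h\eta$ and (\ref{small}) give, for large $R$,
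\[
\int f'(u)|\nabla u|^{2}\eta^{2}\leq CR^{-2}\left(G+\sqrt{K\Phi}\right).
\]
Multiplying (\ref{eq}) by $f(u)\eta^{2}$ and by $u\eta^{2}$, we then obtain
\[
\Phi\leq CR^{-2}\left(G+\sqrt{K\Phi}\right),\qquad G\leq2\sqrt{K\Phi}+CR^{-2}K.
\]
Hence $\Phi\leq CR^{-4}K$, and $G\leq CR^{-2}K=o(R^{n-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} (2)]
From here on the argument is that of \cite{DF}, where this step does not use the sign of $f$. Adding dummy variables, we may assume $n=10$. By \cite[Lemma 2.1]{CFRS}, stability with the test function $(x\cdot\nabla u)\psi$ gives, for radial Lipschitz $\psi$ of compact support,
\[
\int\left(8\psi^{2}+2r\psi\psi'\right)|\nabla u|^{2}-\left(4r\psi\psi'+r^{2}\psi'^{2}\right)u_{r}^{2}\leq0.
\]
Take $\psi=\min(1,\rho^{4}r^{-4})\zeta$, where $\zeta$ is the logarithmic cut-off between $R>\rho$ and $R^{2}$. Both coefficients vanish for $\rho<r<R$, and so
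\[
8\int_{B_{\rho}}|\nabla u|^{2}\leq\frac{C\rho^{8}}{\log R}\int_{B_{R^{2}}\setminus B_{R}}r^{-8}|\nabla u|^{2}.
\]
By Lemma \ref{energy} the right hand side tends to $0$ as $R\to\infty$. Thus $u$ is constant.
\end{proof}

\subsection{Higher dimensions}

Now let $f$ be smooth with zeros of finite order, which implies (M). For $p\geq2$ put
\[
m=\frac{2}{p-1},\qquad n_{p}=2+\frac{4p}{p-1}+4\sqrt{\frac{p}{p-1}}.
\]
The number $n_{p}$ is irrational, and $N(p)$ is the least integer above it. Theorem \ref{All} follows from Theorem \ref{Main} (1) and the next two propositions.

\begin{proposition}
Suppose that (H) fails and that $n<N(p)$ whenever $f$ has a nonabsorbing zero of order $p$. Then every bounded stable solution is constant.
\end{proposition}

\begin{proof}
Let $p$ be the order of the zero $z=0$ in Lemma \ref{zero}, so that $f(s)=a_{0}s^{p}+O(|s|^{p+1})$, $a_{0}\neq0$. If $p=1$, then $a_{0}<0$. Let $w$ be $\max(u,0)$ or $\min(u,0)$, and fix a small $\delta$. If $sf(s)<0$ on the corresponding side of $0$, then $-wf(w)\geq c|w|^{p+1}$ outside $S$. If not, $w^{2}f'(w)-wf(w)\geq c|w|^{p+1}$ outside $S$. In the first case we use (\ref{test}) alone, and in the second we combine it with stability. Either way,
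\[
\int|w|^{p+1}\eta^{2}\leq CR^{-2}K+C\int_{S}\eta^{2}.
\]
By (\ref{test}), $G$ obeys the same bound. Absorbing the last term by (\ref{small}), we get for large $R$
\begin{equation}
G+\int|u|^{p+1}\eta^{2}\leq CR^{-2}K. \label{cacc}
\end{equation}
If $p=1$ this forces $u\equiv0$. Let $p\geq2$ and suppose $u\not\equiv0$. Put $M(R)^{2}=R^{-n}K$. H\"{o}lder's inequality and (\ref{cacc}) give $M(R)\leq CR^{-m}$. So we can choose $R_{i}$ maximizing $R^{m/2}M(R)$ over $[i,\infty)$. Let
\[
v_{i}(x)=\frac{u(R_{i}x)}{M(R_{i})},\qquad\kappa_{i}=R_{i}^{2}M(R_{i})^{p-1}\leq C.
\]
Then $\int v_{i}^{2}\eta_{\rho}^{2}\leq\rho^{n-m}$ for $\rho\geq1$, with equality for $\rho=1$. By (\ref{cacc}), $|\nabla v_{i}|^{2}+\kappa_{i}|v_{i}|^{p+1}$ is bounded in $L_{loc}^{1}$. Along a subsequence, $\kappa_{i}\to\kappa$ and $v_{i}\to v$ in $L_{loc}^{2}$ and almost everywhere. The limit belongs to $H_{loc}^{1}$, and
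\[
v\not\equiv0,\qquad\int_{B_{\rho}}v^{2}\leq C\rho^{n-m}\quad(\rho\geq1).
\]
On the range of $u$ we have $|f(s)|\leq C|s|^{p}$ and $|f'(s)|\leq C|s|^{p-1}$. So the rescaled $f(u)$ and $f'(u)$ are locally equi-integrable, and $v$ is a stable weak solution of $-\Delta v=\kappa a_{0}v^{p}$, with $\kappa|v|^{p+1}\in L_{loc}^{1}$.

Let $w$ be the positive or the negative part of $v$. On $\{w>0\}$ the equation reads $-\Delta w=bw^{p}$ for a constant $b$. If $b\leq0$, then $w$ is subharmonic by Kato's inequality. Its averages tend to $0$, so $w=0$.

If $b>0$, the zero is nonabsorbing and $n<n_{p}$. We use Farina's argument \cite{F} with a truncation. We can choose $1\leq q<2p-1+2\sqrt{p(p-1)}$ with $n<2(p+q)/(p-1)$. Then $\vartheta=(q+1)^{2}/(4q)<p$. Let
\[
\beta(w)=w\min(w,L)^{(q-1)/2},\qquad\gamma(w)=\int_{0}^{w}\beta'^{2},
\]
so that $w\gamma\leq\vartheta\beta^{2}$ and $\gamma\leq\vartheta\beta\beta'$. Test the equation with $\gamma(w)\psi^{2}$ and stability with $\beta(w)\psi$. Since $\vartheta<p$, this gives
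\[
\int w^{p-1}\beta(w)^{2}\psi^{2}\leq C\int\beta(w)^{2}|\nabla\psi|^{2},
\]
with $C$ independent of $L$. Now $w^{p-1}\geq\beta^{2(p-1)/(q+1)}$. Take for $\psi$ a high power of a standard cut-off function, apply H\"{o}lder's inequality and let $L\to\infty$:
\[
\int_{B_{\rho}}w^{p+q}\leq C\rho^{n-2(p+q)/(p-1)}\to0\quad\text{as }\rho\to\infty.
\]
So $w=0$ in this case too, which contradicts $v\not\equiv0$.
\end{proof}

\begin{proposition}
If $f$ has a nonabsorbing zero of order $p$ and $n\geq N(p)$, then (\ref{eq}) has a nonconstant bounded stable radial solution, whether or not (H) holds.
\end{proposition}

\begin{proof}
After a translation and a change of sign, $f(s)=a_{0}s^{p}(1+O(s))$ with $a_{0}>0$ for small $s>0$. Let $u_{\alpha}$ be the radial solution with $u_{\alpha}(0)=\alpha>0$. While it is positive, the functions $\xi=r^{2}f(u_{\alpha})/u_{\alpha}$ and $\zeta=-ru_{\alpha}'/u_{\alpha}$ of $\log r$ satisfy
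\[
\dot{\xi}=\xi\left(2-(q-1)\zeta\right),\qquad\dot{\zeta}=\xi-(n-2)\zeta+\zeta^{2},
\]
where $q=u_{\alpha}f'(u_{\alpha})/f(u_{\alpha})=p+O(u_{\alpha})$. For $q\equiv p$ this system has a hyperbolic sink at $(\xi_{\ast},m)$, with $\xi_{\ast}=m(n-2-m)$. Since $n>n_{p}$, we have $p\xi_{\ast}<(n-2)^{2}/4$. Moreover, the trajectory of the regular radial solution $U$ of $-\Delta U=a_{0}U^{p}$, $U(0)=1$, satisfies $\xi<\xi_{\ast}$ and converges to the sink (\cite{JL,Wa}).

Take a small ellipse around the sink which is positively invariant whenever $|q-p|$ is small enough. As $\alpha\to0$, $\alpha^{-1}u_{\alpha}(\alpha^{-1/m}r)\to U$ in $C_{loc}^{1}$. So for small $\alpha$ the trajectory of $u_{\alpha}$ follows that of $U$ into the ellipse. There $\zeta$ is positive and bounded, so $u_{\alpha}$ remains in $(0,\alpha]$, and the trajectory stays in the ellipse forever. It follows that $r^{2}f'(u_{\alpha})=q\xi\leq(n-2)^{2}/4$ for all $r$. By Hardy's inequality $u_{\alpha}$ is stable. Being radial and nonconstant, it is not one dimensional.
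\end{proof}

\end{document}
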